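\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\MOD}{mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
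\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}

\title[Density and measure of $\bg$-vector fans]{The $\bg$-vector fan is dense exactly for $E$-tame algebras and has full measure for tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Plamondon and Yurikusa showed that tame algebras have dense $\bg$-vector fans. We strengthen their theorem in two directions. First, the fan of a finite-dimensional algebra is dense if and only if the algebra is $E$-tame, as conjectured by Asai and Iyama. Second, for a tame algebra with $n$ simple modules, the complement of the open maximal cones has measure zero, as conjectured by Br\"ustle, Smith and Treffinger. In fact its Hausdorff dimension is bounded by a constant smaller than $n$ which depends only on $n$. As an application, we prove Demonet's conjecture and the second brick-Brauer--Thrall conjecture for algebras with two simple modules.
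\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda$ be a finite-dimensional basic algebra over an algebraically closed field, with $n$ simple modules. Its $2$-term silting complexes define a simplicial fan in $\bR^n$, called the $\bg$-vector fan \cite{AIR,DIJ}. The size of this fan reflects the complexity of $\Lambda$. It is complete precisely when $\Lambda$ is $\tau$-tilting finite \cite{DIJ,As21}, and Plamondon and Yurikusa proved that it is dense when $\Lambda$ is tame \cite[Theorem 4.1]{PY}. Algebras with a dense fan are called \emph{$\bg$-tame} \cite{AY}.

Many wild algebras are $\bg$-tame, and a dense open set can have small measure. One may therefore ask which hypothesis is really responsible for density, and how much of $\bR^n$ the fan of a tame algebra can miss. This paper addresses both questions.

A vector $\bg\in\bZ^n$ is \emph{tame} if $\Hom(X,\Sigma Y)=0$ for a general pair $X,Y$ of $2$-term complexes of class $\bg$. The algebra is \emph{$E$-tame} if all $\bg\in\bZ^n$ are tame \cite{DF,AI}.

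\begin{theorem}[Theorem \ref{theo::density}]\label{theo::introDensity}
The $\bg$-vector fan of $\Lambda$ is dense in an open cone $C\subset\bR^n$ if and only if every lattice point of $C$ is tame. In particular, $\Lambda$ is $\bg$-tame if and only if it is $E$-tame.
\end{theorem}

The last equivalence was conjectured by Asai and Iyama \cite[Figure 1]{AI}. Haerizadeh and Yurikusa \cite{HY} established it for finite-dimensional Jacobian algebras of non-degenerate quivers with potentials, outside three mutation classes. Tame algebras are $E$-tame by \cite{GLFS} and \cite[Theorem 3.8]{PY}, so Theorem~\ref{theo::introDensity} contains the theorem of Plamondon and Yurikusa.

For tame algebras we obtain much more than density. Let $\Omega$ be the union of the interiors of the maximal cones of the fan. Let $\Omega_\rho\subset\Omega$ be the part coming from basic silting objects whose $\bg$-vector has $\ell^1$-norm at most $\rho$, and let $\bB_\rho$ be the closed $\ell^1$-ball of radius $\rho$.

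\begin{theorem}[Theorem \ref{theo::measure}]\label{theo::introMeasure}
For every $n$ there are constants $c,\varepsilon>0$ such that every tame algebra with $n$ simple modules satisfies
\[
\vol(\bB_1\setminus\Omega_\rho)\le c\rho^{-\varepsilon}\qquad\text{for all }\rho\ge1.
\]
The set $\bR^n\setminus\Omega$ has measure zero, and its Hausdorff dimension is at most $n-\varepsilon/(n+\varepsilon)$.
\end{theorem}

By \cite[Theorem 3.17]{As21}, the set $\bR^n\setminus\Omega$ is the closure of the union of the walls defined by semistable modules. Algebras for which it has measure zero are called \emph{$\tau$-tilting tame} in \cite{BST}. Thus tame algebras are $\tau$-tilting tame, which proves \cite[Conjecture 3.22]{BST}. The closest earlier result is due to Asai \cite{As22}, who treated special biserial algebras by describing the complement of the fan explicitly. The uniform estimate does not extend to $E$-tame algebras, because $\tau$-tilting finite algebras with two simple modules can subdivide a quadrant arbitrarily finely \cite{AHIKM}.

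The proof of Theorem~\ref{theo::introDensity} has the following application.

\begin{corollary}[Theorem \ref{theo::rankTwo}]
Let $n=2$. If $\Lambda$ is $\bg$-tame, then it is $\tau$-tilting tame. If $\Lambda$ is $\tau$-tilting infinite, then some lattice point lies outside its fan, and $\Lambda$ has infinitely many bricks of the same dimension.
\end{corollary}

The second assertion settles, for $n=2$, Demonet's conjecture \cite[Question 3.49]{De} and the second brick-Brauer--Thrall conjecture. That the former implies the latter is a recent theorem of Mousavand and Paquette \cite{MP}. The first assertion is conjectured for all $n$ in \cite{PY}; we do not prove it for wild algebras with $n\ge3$.

The method of \cite{PY} is to twist a silting object along one-parameter families of bricks. It has no direct analogue for a tame vector of a general algebra, since such a vector need not lie in the closure of the fan (Example~\ref{ex::isolated}). We use three other ingredients. The first is a gap theorem: the $E$-invariant of the multiples of a non-tame vector grows quadratically. Its proof is a generic version of the matrix reductions of Drozd, Crawley-Boevey, Belitskii and Sergeichuk \cite{Dr,CB,Se}; compare \cite{BD}, where such reductions are restricted to bricks. The second is that the $E$-invariant cannot increase along the Euclidean algorithm in a plane of tame vectors. The third is a bound, by the absolute constant $9$, on the multiplicities which relate the two extremal completions of a presilting object over a tame algebra. It allows us to count lattice points outside $\Omega$.

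Section~\ref{sect::recollections} lists the known results that we use. The gap theorem is proved in Section~\ref{sect::gap}, Theorem~\ref{theo::introDensity} in Section~\ref{sect::density}, and Theorem~\ref{theo::introMeasure} in Section~\ref{sect::measure}, which is independent of the two preceding sections. Section~\ref{sect::rankTwo} treats the case $n=2$.

\section*{Notations and conventions}

The base field $k$ is algebraically closed, of any characteristic. Unless stated otherwise, modules are finite-dimensional right $\Lambda$-modules. We write $\Sigma$ for the suspension of $D^b(\MOD\Lambda)$, $\nu$ for the Nakayama functor, and $\cK$ for the full subcategory $K^{[-1,0]}(\proj\Lambda)$ of $2$-term complexes. Silting and presilting objects lie in $\cK$ unless stated otherwise, and are considered up to isomorphism. The indecomposable projectives identify $K_0(\proj\Lambda)$ with $\bZ^n$, and $|\cdot|$ is the $\ell^1$-norm. The pairing of $\theta\in\bR^n$ with the dimension vector of $M$ is written $\langle\theta,M\rangle$.

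\section{Recollections on $\bg$-vectors and silting objects}\label{sect::recollections}

\subsection{The $E$-invariant}

For $X\in\cK$, and for $Y$ a module or an object of $\cK$, put $e(X,Y)=\dim\Hom(X,\Sigma Y)$. Then $e(X,Y)=e(X,H^0Y)$. For a module $M$, the spaces $\Hom(X,M)=\Hom(H^0X,M)$ and $\Hom(X,\Sigma M)$ are the kernel and cokernel of $\Hom(X^0,M)\to\Hom(X^{-1},M)$. So a short exact sequence of modules gives a six-term exact sequence, and
\begin{equation}\label{eq::euler}
\langle[X],M\rangle=\dim\Hom(X,M)-e(X,M),\qquad e(X,M)=\dim\Hom(M,H^{-1}\nu X).
\end{equation}
If $X$ is a minimal projective presentation, then $H^{-1}\nu X=\tau H^0X$.

Write $\bg\in\bZ^n$ as $[P^{\bg_+}]-[P^{\bg_-}]$, where the two projectives have no common summand, and put $\Hom(\bg)=\Hom(P^{\bg_-},P^{\bg_+})$. Let $e(\bg,\bh)$ be the minimum of $e(X,Y)$ over all $X,Y\in\cK$ of classes $\bg,\bh$, and define $e(\bg,M)$ in the same way. Thus $\bg$ is tame when $e(\bg,\bg)=0$. A general map between two projectives splits off their common summands. Hence these minima are attained on a dense open subset of any space of maps between projectives with the given classes. A presilting object of class $\bg$ has an open orbit in $\Hom(\bg)$. We refer to \cite{DF} for these facts.

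\begin{theorem}[Theorem 4.4 of \cite{DF}; see also Section 2 of \cite{AI}]\label{theo::DF}
If $e(\bg,\bg')=e(\bg',\bg)=0$, then a general element of $\Hom(\bg+\bg')$ is the direct sum of two objects of classes $\bg$ and $\bg'$.
\end{theorem}

\begin{lemma}\label{lemm::e}
\begin{enumerate}
\item The function $e$ is subadditive in each variable, and $e(\bg,\bh)\le|\bg|\,|\bh|\dim\Lambda$.
\item If $e(\bg,\bg')=e(\bg',\bg)=0$, then $e(\bg+\bg',-)=e(\bg,-)+e(\bg',-)$ on vectors and on modules, and $e(-,\bg+\bg')=e(-,\bg)+e(-,\bg')$.
\item If $\bg$ is tame and $m\ge0$, then $e(m\bg,-)=m\,e(\bg,-)$ and $e(-,m\bg)=m\,e(-,\bg)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take direct sums of general objects, and note that $\Hom(X,\Sigma Y)$ is a quotient of $\Hom(X^{-1},Y^0)$. Theorem~\ref{theo::DF} gives the reverse inequalities needed for (2), and (3) follows by induction.
\end{proof}

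\subsection{Semistability}

A module $M$ is \emph{$\theta$-semistable} if $\langle\theta,M\rangle=0$ and $\langle\theta,N\rangle\le0$ for all submodules $N$.

\begin{theorem}[Theorem 4.3 of \cite{AI}; see also \cite{Fei}]\label{theo::AI}
Let $\bg$ be tame, let $M$ be a module and let $X\in\Hom(\bg)$ be general. If $\langle\bg,-\rangle$ is non-negative on all quotients of $M$, then $e(X,M)=0$. If it is non-positive on all submodules of $M$, then $\Hom(X,M)=0$.
\end{theorem}

\begin{corollary}\label{coro::max}
For all $\bg$ and all submodules $N\subset M$, we have $e(\bg,M)\ge-\langle\bg,M/N\rangle$. Equality holds if $\bg$ is tame and $N$ maximizes $\langle\bg,-\rangle$ among the submodules of $M$.
\end{corollary}
\begin{proof}
We have $e(X,M)\ge e(X,M/N)\ge-\langle\bg,M/N\rangle$ for every $X$ of class $\bg$. In the second situation, Theorem~\ref{theo::AI} gives $e(X,N)=0$ and $\Hom(X,M/N)=0$ for general $X$, so both inequalities are equalities.
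\end{proof}

\subsection{Silting objects}

Let $T=\bigoplus_{i=1}^nT_i$ be a basic silting object. The $[T_i]$ form a basis of $\bZ^n$ and span a maximal cone $C(T)$ of the fan. They are \emph{sign-coherent}, that is, they lie in one closed orthant. In particular $|\cdot|$ is linear on $C(T)$. Every basic presilting object is a summand of some such $T$. See \cite{AIR,DIJ}.

\begin{theorem}[Theorems 3.17 and 4.7 of \cite{As21}]\label{theo::Asai}
A lattice point $\bg$ lies in $\Omega$ if and only if there is no non-zero $\bg$-semistable module. The fan is complete if and only if $\Lambda$ is $\tau$-tilting finite.
\end{theorem}

\begin{theorem}[\cite{KY,BY}]\label{theo::heart}
The category
\[
\cH_T=\{X\in D^b(\MOD\Lambda)\mid\Hom(T,\Sigma^mX)=0\text{ for }m\ne0\}
\]
is the heart of a bounded $t$-structure, and $\Hom(T,-)$ is an equivalence from $\cH_T$ to $\MOD\End(T)$. Every simple object of $\cH_T$ has the form $M$ or $\Sigma M$ for a module $M$.
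\end{theorem}

Thus $\dim\Hom(T_i,X)$ is the multiplicity in $X\in\cH_T$ of a simple object, which we call \emph{dual} to $T_i$.

\subsection{General presentations over tame algebras}

The following consequence of Crawley-Boevey's theorem \cite[Theorem D]{CB} is due to Geiss, Labardini-Fragoso and Schr\"oer.

\begin{theorem}[\cite{GLFS}; Theorem 3.8 of \cite{PY}]\label{theo::GLFS}
Let $\Lambda$ be tame and $\bg\in\bZ^n$. There is a presilting object $G$ such that a general element of $\Hom(\bg)$ is a direct sum of complexes $G\oplus H$, where $H$ is a minimal projective presentation of a module $M\cong\tau M$ and $e(G,H)=e(H,G)=0$.
\end{theorem}

\section{Multiples of non-tame $\bg$-vectors}\label{sect::gap}

In this section $\Lambda$ is arbitrary.

\begin{theorem}[Gap theorem]\label{theo::gap}
If $\bg$ is not tame, then $e(m\bg,m\bg)\ge m^2$ for all $m\ge1$.
\end{theorem}

The bound is attained by the vector $(1,-1)$ for the $3$-Kronecker algebra. To prove it, we bring a general element of $\Hom(\bg)$ to normal form one block at a time, and keep track of the morphisms between two independent general elements.

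\subsection{Slices}

Put $R=\End(P^{\bg_+})\times\End(P^{\bg_-})$ and $N=\Hom(\bg)$. Then $N$ is an $R$-bimodule, with the first factor acting on the left and the second on the right. For $a,b\in N$, the cokernel of
\[
\partial_{a,b}\colon R\to N,\qquad x\mapsto bx-xa,
\]
is $\Hom(a,\Sigma b)$. We have the Leibniz rule $\partial_{a,c}(yx)=\partial_{b,c}(y)x+y\partial_{a,b}(x)$. Replacing $\bg$ by $m\bg$ replaces $R$ and $N$ by $\Mat_m(R)$ and $\Mat_m(N)$.

Consider quadruples $(S,J,L,\cB)$ in which
\begin{itemize}
\item $S$ is a unital subalgebra of $R$;
\item $J\supset\rad S$ is an ideal of $S$ such that $S/J$ is commutative;
\item $L$ is an $S$-subbimodule of $N$;
\item $\cB\subset N$ is a smooth irreducible locally closed subvariety with $\cB+L=\cB$.
\end{itemize}
A linear complement of $L$ identifies $\cB$ with $\cB/L\times L$. In this section, a point of $\cB^r$ is called \emph{general} if its image in $(\cB/L)^r$ lies in a suitable dense open set. So general points remain general after translation by $L^r$. Put $R_{a,b}=\partial_{a,b}^{-1}(L)$.

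\begin{definition}
The quadruple is a \emph{slice} if
\begin{enumerate}
\item[(S1)] $R_{a,a}+\rad S=S$ and $\im\partial_{a,a}+T_a\cB=N$ for general $a\in\cB$;
\item[(S2)] $R_{a,b}+\rad S=J$ and $\im\partial_{a,b}+L=N$ for general $(a,b)\in\cB^2$.
\end{enumerate}
\end{definition}

For example, $(R,R,N,N)$ is a slice.

\subsection{Layers}

Fix a slice with $L\ne0$ and a maximal proper $S$-subbimodule $L'\subset L$. The \emph{layer} $\bar L=L/L'$ is a simple bimodule. So $\bar L=\Hom_k(V,W)$ for simple left $S$-modules $V$ and $W$, which we take to be equal if they are isomorphic. We write $x_V$ for the action of $x\in S$ on $V$. Call $V$ \emph{frozen} if $JV=0$. A frozen module has dimension one. If $V$ is not frozen, then $\End_k(V)$ is a direct factor of $J/\rad S$.

Let $(a,b)$ be general, or let $a=b$ be general. Since $R_{a,b}\subset S$, this space depends only on $a$ and $b$ modulo $L$. The map $\partial_{a,b}$ induces $\delta_{a,b}\colon R_{a,b}\to\bar L$. We have $R_{b,c}R_{a,b}\subset R_{a,c}$ and, for $l,l'\in L$,
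\begin{equation}\label{eq::delta}
\delta_{a,c}(yx)=\delta_{b,c}(y)x+y\delta_{a,b}(x),\qquad
\delta_{a+l,b+l'}(x)=\delta_{a,b}(x)+\bar l'x-x\bar l.
\end{equation}

Put $\fr_{a,b}=R_{a,b}\cap\rad S$. The radical kills $\bar L$ on both sides. So by \eqref{eq::delta} and (S1), the space $\delta_{a,b}(\fr_{a,b})$ is a subbimodule of $\bar L$, and it depends only on $a$ and $b$ modulo $L$. It is therefore $0$ or $\bar L$. Which of the two occurs is decided by ranks of linear maps, so the answer is the same for all general $(a,b)$, and likewise for all general $a=b$. We call the layer \emph{regular for pairs} if $\delta_{a,b}(\fr_{a,b})=\bar L$ for general $(a,b)$, and \emph{regular for points} if $\delta_{a,a}(\fr_{a,a})=\bar L$ for general $a$.

\begin{lemma}\label{lemm::regular}
If $V$ or $W$ is not frozen, then the layer is regular for pairs if and only if it is regular for points.
\end{lemma}
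\begin{proof}
Suppose that $V$ is not frozen. By (S2), there are $x\in R_{a,b}$ and $x'\in R_{b,a}$ with $x_V=x'_V=1$. Right multiplication by these elements gives maps $\fr_{b,b}\to\fr_{a,b}$ and $\fr_{a,b}\to\fr_{b,b}$, which preserve the value of $\delta$ by \eqref{eq::delta}. If $W$ is not frozen, multiply on the left instead.
\end{proof}

\begin{lemma}[Wild layers]\label{lemm::wild}
Suppose that $V$ and $W$ are frozen and that the layer is not regular for pairs. Then $e(m\bg,m\bg)\ge m^2$ for all $m\ge1$.
\end{lemma}
\begin{proof}
Here $\dim\bar L=1$ and $J\bar L=\bar LJ=0$. We first show that $\delta_{a,b}=0$ for general $(a,b)$. By (S1), some $y\in R_{b,b}\cap J$ lifts the unit of $J/\rad S$. For $x\in R_{a,b}$ we have $x-yx\in\fr_{a,b}$. Hence
\[
\delta_{a,b}(x)=\delta_{a,b}(yx)=\delta_{b,b}(y)x+y\delta_{a,b}(x)=0.
\]

Let $\cB_m\subset\Mat_m(N)$ be the smooth irreducible variety of matrices with diagonal entries in $\cB$ and other entries in $L$. Consider the conjugation map $\GL_m(R)\times\cB_m\to\Mat_m(N)$ at the point $(1,\operatorname{diag}(a_1,\dots,a_m))$, with $(a_1,\dots,a_m)$ general. The image of its differential is $\im\partial_{a_i,a_i}+T_{a_i}\cB$ in position $(i,i)$, and $\im\partial_{a_i,a_j}+L$ in position $(j,i)$ for $j\neq i$. By (S1) and (S2) the differential is surjective, so the map is dominant. Consequently $e(m\bg,m\bg)$ is the dimension of the cokernel of $\partial_{A,A'}$ for $(A,A')$ in a dense open subset of $\cB_m^2$.

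Take such a pair, with diagonal entries $a_i$ and $a'_j$ such that every $(a_i,a'_j)$ is general. Let $K$ be the space of matrices $x$ with $x_{ji}\in R_{a_i,a'_j}$ for all $i,j$. By (S2), it has codimension $m^2\dim N/L$ in $\Mat_m(R)$. For $x\in K$,
\[
(\partial_{A,A'}x)_{ji}=\partial_{a_i,a'_j}(x_{ji})+\sum_{t\ne j}A'_{jt}x_{ti}-\sum_{t\ne i}x_{jt}A_{ti}\ \in\ L'+LJ+JL=L'.
\]
So the rank of $\partial_{A,A'}$ is at most $m^2(\dim N/L+\dim L')=m^2(\dim N-1)$.
\end{proof}

\begin{lemma}[Reduction]\label{lemm::reduction}
If the hypothesis of Lemma~\ref{lemm::wild} fails, then there is a slice of the form $(S',J',L',\cB')$.
\end{lemma}
\begin{proof}
In each case below, $S'$ will be a subalgebra of $S$ containing $\rad S$, so that $\rad S\subset\rad S'$. The variety $\cB'\subset\cB$ will be an $L'$-stable affine subbundle over a dense open subset of $\cB/L$. It is then smooth and irreducible, its general points and pairs are general in $\cB$, and $T_a\cB=T_a\cB'+L$. Also $\partial_{a,b}^{-1}(L')=\ker\delta_{a,b}$. It thus suffices to check, for general $a$ and $(a,b)$ in $\cB'$, that
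\begin{enumerate}
\item[(i)] $\ker\delta_{a,a}+\rad S'=S'$ and $\im\delta_{a,a}+(T_a\cB'\cap L)/L'=\bar L$;
\item[(ii)] $\ker\delta_{a,b}+\rad S'=J'$ and $\delta_{a,b}$ is surjective.
\end{enumerate}
If the layer is regular for pairs, then $\delta_{a,b}$ is surjective and $R_{a,b}=\ker\delta_{a,b}+\fr_{a,b}$, so (ii) holds with $J'=J+\rad S'$ whenever $J\subset S'$.

\smallskip
\noindent\emph{Case 1: the layer is regular for points.} It is also regular for pairs, by Lemma~\ref{lemm::regular} or by our hypothesis. Take $S'=S$ and $J'=J$, and let $\cB'$ correspond to $\cB/L\times L'$. Then (ii) holds by the above, and (i) holds by the same argument with $a=b$.

\smallskip
From now on the layer is not regular for points. Then $\delta_{a,a}$ induces a derivation from $R_{a,a}/\fr_{a,a}=S/\rad S$ to $\bar L$. This algebra is separable, so the derivation is inner:
\begin{equation}\label{eq::inner}
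\delta_{a,a}(x)=\alpha(a)x-x\alpha(a)\quad\text{for some }\alpha(a)\in\bar L.
\end{equation}
The element $\alpha(a)$ is unique if $V\ne W$, and unique up to adding a scalar if $V=W$. For $x\in R_{a,b}$, put $\gamma_{a,b}(x)=\delta_{a,b}(x)-\alpha(b)x+x\alpha(a)$. These maps satisfy the Leibniz rule, and $\gamma_{a,a}=0$. If the layer is not regular for pairs, $\gamma_{a,b}$ therefore induces a morphism of $S$-bimodules $J/\rad S\to\bar L$. Such a morphism is zero if $V\ne W$, and is a scalar multiple of $x\mapsto x_V$ if $V=W$.

\smallskip
\noindent\emph{Case 2: $V\ne W$.} We have $\alpha(a)=\delta_{a,a}(x)$ for any $x\in R_{a,a}$ with $x_V=1$ and $x_W=0$. Over a dense open subset of $\cB/L$, this linear system has a solution $x$ which is regular in $a$. So $\alpha$ is a regular map there, and $\alpha(a+l)=\alpha(a)+\bar l$ by \eqref{eq::delta}. Fix $\alpha_0\in\Hom_k(V,W)$ of maximal rank, and put
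\[
\cB'=\alpha^{-1}(\alpha_0),\qquad S'=\{x\in S\mid\alpha_0x=x\alpha_0\},\qquad J'=(J\cap S')+\rad S'.
\]
The algebra $S'/J'$ is a subquotient of $S/J$, hence commutative. Since $\alpha_0$ is injective or surjective, the map $x\mapsto\alpha_0x-x\alpha_0$ sends $S$ onto $\bar L$. This gives (i).

If $V$ and $W$ are both frozen, then $J\subset S'$ and the layer is regular for pairs by hypothesis, so (ii) holds. Otherwise the layer is not regular for pairs, so $\gamma_{a,b}=0$ and $\delta_{a,b}(x)=\alpha_0x-x\alpha_0$. For (ii), it remains to see that this formula sends $J$ onto $\bar L$. This is clear if neither module is frozen. If only $V$ is frozen, then $\dim V=1$ and $\alpha_0$ is injective, so $J\alpha_0=\bar L$. If only $W$ is frozen, then $\alpha_0$ is surjective, so $\alpha_0J=\bar L$.

\smallskip
\noindent\emph{Case 3: $V=W$ is frozen.} Then $\delta_{a,a}=0$ by \eqref{eq::inner}, and the layer is regular for pairs by hypothesis. So $(S,J,L',\cB)$ satisfies (i) and (ii).

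\smallskip
\noindent\emph{Case 4: $V=W$ is not frozen.} The layer is not regular for pairs. Fix a general $a_0$ and a value of $\alpha(a_0)$. For general $b$, choose the scalar in $\alpha(b)$ so that $\gamma_{a_0,b}=0$. Explicitly, $\alpha(b)=\alpha(a_0)+\delta_{a_0,b}(x)$ for any $x\in R_{a_0,b}$ with $x_V=1$. As in Case 2, the map $\alpha$ is regular over a dense open subset of $\cB/L$, and $\alpha(b+l)=\alpha(b)+\bar l$. For $y\in R_{a,b}$ and $x\in R_{a_0,a}$ with $x_V=1$, the Leibniz rule gives $0=\gamma_{a_0,b}(yx)=\gamma_{a,b}(y)$. Hence
\[
\delta_{a,b}(y)=\alpha(b)y_V-y_V\alpha(a).
\]
Fix a basis of $V$, let $\Delta\subset\End_k(V)$ be the diagonal matrices, and put
\[
\cB'=\alpha^{-1}(\Delta),\qquad S'=\{x\in S\mid x_V\in\Delta\},\qquad J'=\{x\in J\mid x_V=0\}.
\]
Then $\rad S'=\rad S$, and $S'/J'\cong\Delta\times S/J$ is commutative. For general $a\in\cB'$, the eigenvalues of $\alpha(a)$ are distinct. So $\ker\delta_{a,a}=R_{a,a}\cap S'$, and $\im\delta_{a,a}$ is a complement of $\Delta=(T_a\cB'\cap L)/L'$. This gives (i). For general $(a,b)$, the matrices $\alpha(a)$ and $\alpha(b)$ have no common eigenvalue, so $z\mapsto\alpha(b)z-z\alpha(a)$ is a bijection of $\End_k(V)$. This gives (ii).
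\end{proof}

\subsection{Proof of the gap theorem}

Choose a slice with $\dim L$ minimal. If $L=0$, then (S2) says that $\bg$ is tame. Otherwise Lemma~\ref{lemm::reduction} shows that any layer satisfies the hypothesis of Lemma~\ref{lemm::wild}. This proves Theorem~\ref{theo::gap}.\qed

\begin{corollary}\label{coro::closure}
Every lattice point in the closure of the $\bg$-vector fan is tame.
\end{corollary}
\begin{proof}
Let $\bg$ be such a point, and let $\bg'$ be a rational point of the fan. For some $m\ge1$, the vector $m\bg'$ is the class of a presilting object, so $e(m\bg',m\bg')=0$. By Lemma~\ref{lemm::e}(1),
\[
e(m\bg,m\bg)\le m^2\,|\bg-\bg'|\,(|\bg|+|\bg'|)\dim\Lambda.
\]
This is less than $m^2$ if $\bg'$ is close enough to $\bg$. So $\bg$ is tame by Theorem~\ref{theo::gap}.
\end{proof}

\section{Density of the $\bg$-vector fan}\label{sect::density}

\begin{theorem}\label{theo::density}
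Let $\Lambda$ be any finite-dimensional basic algebra, and let $C\subset\bR^n$ be an open cone. The $\bg$-vector fan is dense in $C$ if and only if all lattice points of $C$ are tame.
\end{theorem}

One implication is Corollary~\ref{coro::closure}. The other cannot be proved one vector at a time, as the following example shows.

\begin{example}\label{ex::isolated}
Let $\Lambda$ have two indecomposable projectives, with $\End(P_1)=k[x]/(x^2)$, $\End(P_2)=k[y]/(y^2)$ and $\Hom(P_1,P_2)=0$. Let the bimodule $\Hom(P_2,P_1)$ have basis $\alpha,\beta,x\alpha,\beta y$, with $x\beta=\alpha y=0$. Then $\partial_{\alpha,\beta}$ is surjective, so $(1,-1)$ is tame. Let $\bg=(r,-s)$ with $r,s>0$. Modulo $\beta y$, the element $y$ acts as zero, and counting dimensions gives
\[
e(\bg,\bg)\ge3rs-2r^2-s^2=(s-r)(2r-s).
\]
Symmetrically, $e(\bg,\bg)\ge(r-s)(2s-r)$. So the only tame lattice points with $\frac12<\frac sr<2$ are those with $r=s$, and no maximal cone meets this open sector. In particular, $(1,-1)$ is not in the closure of the fan.
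\end{example}

\subsection{Adding a projective generator}

The next lemma will prevent $e$ from being locally a non-zero alternating form.

\begin{lemma}\label{lemm::slope}
Let $x,y,p\in\bZ^n$, where $x$ is tame and all coordinates of $p$ are positive. Suppose that there is a number $c$ such that
\[
e(x\pm p,y')=e(x,y')\mp c\qquad\text{for both }y'\in\{y,\,y-p\}.
\]
Then $e(x,y)=0$.
\end{lemma}
\begin{proof}
Write $p=[P]$, so that $P$ is a projective generator. For $Y\in\Hom(y)$ and $\pi\colon P\to Y^0$, let $M=H^0Y$ and let $I_\pi$ be the image of $P$ in $M$. The complex $Y^{-1}\oplus P\to Y^0$ has class $y-p$ and cokernel $M/I_\pi$. So for $(Y,\pi)$ in a dense open set,
\[
e(x',M)=e(x',y)\quad\text{and}\quad e(x',M/I_\pi)=e(x',y-p)\qquad\text{for }x'\in\{x,x\pm p\}.
\]
Fix $Y$ in the projection of this set, and a submodule $N\subset M$ maximizing $\langle x,-\rangle$. Suppose that $e(x,y)\ne0$. Then $N\ne M$ by Corollary~\ref{coro::max}. Since $P$ is a generator, we can choose $\pi$ with $(Y,\pi)$ in the open set and $I_\pi\not\subset N$.

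Let $N'$ maximize $\langle x,-\rangle$ among the submodules containing $I_\pi$. Since
\[
\langle x,N+N'\rangle=\langle x,N'\rangle+\langle x,N\rangle-\langle x,N\cap N'\rangle\ge\langle x,N'\rangle,
\]
we may assume that $N\subset N'$. This inclusion is strict.

By Corollary~\ref{coro::max}, we have $e(x,y)=-\langle x,M/N\rangle$ and $e(x\pm p,y)\ge-\langle x\pm p,M/N\rangle$. Together these give $c=\langle p,M/N\rangle$. The same argument for $M/I_\pi$ gives $c=\langle p,M/N'\rangle$. Thus $\langle p,N'/N\rangle=0$, which is impossible since $N'/N\ne0$.
\end{proof}

\subsection{Irrational rays in rational planes}

\begin{proposition}\label{prop::plane}
Let $\Pi\subset\bR^n$ be a plane spanned by lattice points and containing a lattice point $p$ with positive coordinates. Let $\theta\in\Pi$ be a vector which is not a multiple of a lattice point. If $\theta$ lies in an open cone of $\Pi$ all of whose lattice points are tame, then $\theta\in\Omega$.
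\end{proposition}
\begin{proof}
Choose a basis $(x_0,y_0)$ of $\Pi\cap\bZ^n$ spanning a cone which contains $\theta$. Define $(x_{i+1},y_{i+1})$ to be whichever of $(x_i,x_i+y_i)$ and $(x_i+y_i,y_i)$ spans a cone containing $\theta$. This is the subtractive Euclidean algorithm. Since the slope of $\theta$ is irrational, both kinds of steps occur infinitely often, and the cones $C_i$ spanned by $x_i$ and $y_i$ shrink to the ray of $\theta$. We may thus assume that all lattice points of $C_0$ are tame. Normalize the determinant on $\Pi$ by $\det(x_i,y_i)=1$.

By subadditivity and tameness, both $e(x_i,x_i+y_i)$ and $e(x_i+y_i,y_i)$ are at most $e(x_i,y_i)$. So the sequence $e(x_i,y_i)$ is non-increasing, and we may assume that it has a constant value $\kappa\ge0$. We claim that $\kappa=0$.

By Lemma~\ref{lemm::e}, the function $e$ extends to pairs of rational points of $C_0$, and is convex and homogeneous in each variable. Note that if a convex homogeneous function on a plane cone agrees with a linear form on both boundary rays and at one interior point, then it agrees with that form on the whole cone.

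Let $i$ be an index with $x_{i+1}=x_i$. The function $e(x_i,-)$ takes the values $0,\kappa,\kappa$ at $x_i,\,y_i,\,x_i+y_i$. Hence $e(x_i,y)=\kappa\det(x_i,y)$ for all lattice points $y\in C_i$. Choose three such indices $i<j<l$ with $x_i,x_j,x_l$ distinct. Then $x_j$ is interior to the cone $C'$ spanned by $x_i$ and $x_l$. Convexity in the first variable now gives
\[
e(x,y)=\kappa\det(x,y)\qquad\text{for all lattice points }x\in C',\ y\in C_l.
\]
Take $x=mx_j$ and $y=m(x_l+y_l)$, with $m$ so large that $x\pm p\in C'$ and $y-p\in C_l$. Since $\det(p,y-p)=\det(p,y)$, Lemma~\ref{lemm::slope} applies with $c=-\kappa\det(p,y)$. So $\kappa\det(x,y)=0$. As $\det(x,y)>0$, the claim follows.

Exchanging the roles of the two sequences shows that also $e(y_i,x_i)=0$ for large $i$. Fix such an $i$. By subadditivity, $e$ vanishes on all pairs of lattice points of $C_i$. Let $v=m(x_i+y_i)$, with $m$ so large that $v\pm p\in C_i$. If $M$ is $v$-semistable, then Corollary~\ref{coro::max} and Lemma~\ref{lemm::e}(2) give
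\[
0=e(2v,M)=e(v+p,M)+e(v-p,M)\ge\langle p,M\rangle,
\]
so $M=0$. By Theorem~\ref{theo::Asai}, the point $v$ is interior to a cone $C(T)$. So a general element of $\Hom(v)$ lies in $\add T$. By Theorem~\ref{theo::DF}, it has summands of classes $mx_i$ and $my_i$. Thus $x_i$ and $y_i$ lie in $C(T)$, and their sum is interior to it. Therefore $\theta$, which is a combination of $x_i$ and $y_i$ with positive coefficients, is interior to $C(T)$.
\end{proof}

\subsection{Proof of density}

If the fan is dense in $C$, then the lattice points of $C$ are tame by Corollary~\ref{coro::closure}. Conversely, suppose that they are tame. For $n=1$ the fan is complete, so let $n\ge2$. Let $\bg\in C$ be a lattice point not proportional to $[\Lambda]$, and let $\Pi$ be the plane spanned by $\bg$ and $[\Lambda]$. By Proposition~\ref{prop::plane}, all irrational rays of $\Pi\cap C$ lie in $\Omega$. So $\bg$ is in the closure of $\Omega$. The rays through such points $\bg$ are dense in $C$, which proves Theorem~\ref{theo::density}.\qed

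\section{Measure of the $\bg$-vector fan of a tame algebra}\label{sect::measure}

For a basic presilting object $U$, possibly zero, put $\|U\|=\max(1,|[U]|)$. Thus $\Omega_\rho$ is the union of the interiors of the cones $C(T)$ with $\|T\|\le\rho$.

\begin{theorem}\label{theo::measure}
There are $c,\varepsilon>0$, depending only on $n$, such that if $\Lambda$ is tame, then $\vol(\bB_1\setminus\Omega_\rho)\le c\rho^{-\varepsilon}$ for all $\rho\ge1$. Moreover, $\bR^n\setminus\Omega$ has Hausdorff dimension at most $n-\varepsilon/(n+\varepsilon)$. In particular, $\Lambda$ is $\tau$-tilting tame.
\end{theorem}

Throughout this section, $\Lambda$ is tame. We will show that few lattice points lie outside $\Omega$. Since the maximal cones are unimodular, this bounds the volume outside $\Omega$.

\subsection{Submodules of bricks}

Recall that a subcategory of $\MOD\Lambda$ is \emph{wide} if it is closed under kernels, cokernels and extensions, and that a \emph{brick} is a module with endomorphism algebra $k$. The next lemma comes from the wildness of the five subspace problem.

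\begin{lemma}\label{lemm::four}
Let $\cW$ be a wide subcategory, let $Z\in\cW$, and let $B$ be a brick. Assume one of the following:
\begin{enumerate}
\item $Z$ is a submodule of $B$, and $\Hom(B,\cW)=\Ext^1(B,\cW)=0$;
\item $Z$ is a quotient of $B$, and $\Hom(\cW,B)=\Ext^1(\cW,B)=0$.
\end{enumerate}
Then each simple object of $\cW$ occurs at most $4$ times in a composition series of $Z$ in $\cW$.
\end{lemma}
\begin{proof}
By duality, it suffices to treat (1). Suppose that $S$ occurs at least five times. Choose subobjects $Z_1^-\subset Z_1^+\subset\dots\subset Z_5^-\subset Z_5^+$ of $Z$ in $\cW$, and identifications $Z_r^+/Z_r^-=S$. Put $X^\pm=\bigoplus_rZ_r^\pm\subset B^5$, so that $X^+/X^-=S\otimes k^5$. For $t=(\lambda,\mu)\in k^2$, let $E_t\subset k^5$ be spanned by
\[
(1,0,1,1,1)\quad\text{and}\quad(0,1,1,\lambda,\mu).
\]
Let $X_t\subset X^+$ be the preimage of $S\otimes E_t$. Then $X_t\in\cW$, and the modules $M_t=B^5/X_t$ form an algebraic family over $k^2$.

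By (1), the map $\Mat_5(k)=\End(B^5)\to\Hom(B^5,M_{t'})$ is bijective. Hence
\[
\Hom(M_t,M_{t'})=\{g\in\Mat_5(k)\mid gX_t\subset X_{t'}\}.
\]
Every such $g$ is lower triangular. Indeed, suppose that the last non-zero entry of row $r$ is $g_{rs}$, with $s>r$. For $x\in X_t$, we have $(gx)_r\in Z_r^+\subset Z_s^-$, and $x_{s'}\in Z_s^-$ for all $s'<s$. So $x_s\in Z_s^-$ for all $x\in X_t$. This is false, because the $s$-th coordinate does not vanish on $E_t$.

It follows that $g$ preserves $X^\pm$ and acts on $S\otimes k^5$ through its diagonal part, which must then map $E_t$ into $E_{t'}$. The first spanning vector gives $g_{11}=g_{33}=g_{44}=g_{55}$. The second gives $g_{22}=g_{33}$, and $t=t'$ unless this common value is zero. So each $\End(M_t)$ is local, and the $M_t$ are pairwise non-isomorphic.

This contradicts tameness. Indeed, for a one-parameter family $(N_z)_{z\in k}$, the constructible set $\{(t,z)\mid M_t\cong N_z\}$ projects injectively to $k$, so it has dimension at most one. Hence finitely many such families cannot contain almost all the $M_t$.
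\end{proof}

\subsection{Bongartz completions}\label{subs::Bongartz}

Fix a basic presilting object $U=\bigoplus_{i=1}^rU_i$, and put
\[
\cW_U=\{M\in\MOD\Lambda\mid\Hom(U,M)=\Hom(U,\Sigma M)=0\}.
\]
This is the wide subcategory of $\tau$-tilting reduction \cite{Ja}. If $N$ is a submodule of an object of $\cW_U$, then $\Hom(U,N)=0$. So by \eqref{eq::euler},
\begin{equation}\label{eq::stable}
\langle[U],N\rangle\le0,\quad\text{with equality if and only if }N\in\cW_U.
\end{equation}

Choose a triangle $\Lambda\to T_0\to U_0\to\Sigma\Lambda$ whose last map is a right $\add U$-approximation. Then $U\oplus T_0$ is silting; this is the Bongartz completion \cite{AIR,DF}. Write its basic version as $T=U\oplus V$, where $V=\bigoplus_{j=1}^{n-r}V_j$. If $\Hom(U,\Sigma^mX)=0$ for all $m$, then $\Hom(T_0,\Sigma^mX)\cong H^mX$. Hence
\[
\cW_U=\{X\in\cH_T\mid\Hom(U,X)=0\}.
\]
So $\cW_U$ is a Serre subcategory of $\cH_T$, and its simple objects are the objects $S_j$ dual to the $V_j$.

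Next, complete minimal left $\add U$-approximations to triangles
\begin{equation}\label{eq::mutation}
V_j\to\bigoplus_{i=1}^rU_i^{a_{ij}}\to V'_j\to\Sigma V_j,
\end{equation}
and put $V'=\bigoplus_jV'_j$. By \cite[Theorem 2.31]{AiI}, the object $T'=U\oplus V'$ is silting in $K^b(\proj\Lambda)$. It is again $2$-term. Indeed, since $\Hom(V_j,\Sigma T_0)=0$, every map $V_j\to\Sigma\Lambda$ factors through $U_0$, and hence through the approximation. So $\Hom(V'_j,\Sigma^2\Lambda)=0$, which means that the term of degree $-2$ of $V'_j$ can be split off. Moreover, $V'_j$ has no non-zero summand in $\add U$: its inclusion would lift to the middle term of \eqref{eq::mutation}, against minimality.

\begin{proposition}[Bounded completions]\label{prop::nine}
For all $i$ and $j$, we have $a_{ij}\le9$ and $|[V_j]|\le9|[U]|+n$.
\end{proposition}
\begin{proof}
Fix $i$. Let $L\in\cH_T$ and $L'\in\cH_{T'}$ be the simple objects dual to $U_i$. Any $M\in\cW_U$ lies in $\cH_T$, and $\Sigma M$ lies in $\cH_{T'}$ by \eqref{eq::mutation}. The object $L$ is not a composition factor of $M$, and $L'$ is not one of $\Sigma M$. As negative extensions vanish in a heart, we obtain
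\begin{equation}\label{eq::orthogonal}
\Hom(L',M)=\Hom(L',\Sigma M)=0,\qquad\Hom(M,\Sigma^{-1}L)=\Hom(M,L)=0.
\end{equation}

We have $\Hom(V',\Sigma^mL')=0$ for all $m$. So \eqref{eq::mutation} shows that $L'$ lies in $\cH_T$, and that its composition factors there are $L$, once, and each $S_j$, with multiplicity $a_{ij}$. By \eqref{eq::orthogonal}, no $S_j$ is a quotient of $L'$. We therefore have an exact sequence
\[
0\to Z\to L'\to L\to0
\]
in $\cH_T$, where $Z\in\cW_U$ contains $S_j$ with multiplicity $a_{ij}$.

Each of $L$ and $L'$ is a brick or the suspension of a brick, by Theorem~\ref{theo::heart}. If both are modules, then $Z$ is a submodule of $L'$. If both are suspensions, then $Z$ is a quotient of the module $\Sigma^{-1}L$. In these two cases, \eqref{eq::orthogonal} and Lemma~\ref{lemm::four} give $a_{ij}\le4$. Since $L'\to L$ is non-zero, the only other possibility is that $L'$ and $B=\Sigma^{-1}L$ are modules. We then have an exact sequence of modules
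\[
0\to B\to Z\to L'\to0,\qquad\text{with }\langle[U],B\rangle=-1.
\]

Let $0=Z_0\subset\dots\subset Z_l=Z$ be a composition series in $\cW_U$, and let $N_t$ be the image of $B\cap Z_t$ in $Z_t/Z_{t-1}$. The integers $\langle[U],N_t\rangle$ have sum $-1$. By \eqref{eq::stable}, all $N_t$ lie in $\cW_U$, except for exactly one index $t=s$. Thus $B\cap Z_{s-1}$ lies in $\cW_U$. So does $Z/(B+Z_s)$, which is filtered by the modules $(Z_t/Z_{t-1})/N_t$ with $t>s$. The first of these is a submodule of $B$ and the second is a quotient of $L'$, so both vanish by \eqref{eq::orthogonal}. In other words, $Z_{s-1}$ embeds in $L'$, and $Z/Z_s$ is a quotient of $B$. Lemma~\ref{lemm::four} now gives $a_{ij}\le4+1+4$.

Finally, we bound each coordinate of $[V_j]$ using sign-coherence for $T$ and $T'$. In a coordinate where $[U]$ is non-zero, none of $[V_j]$, $[V'_j]$ and the $[U_i]$ has the opposite sign to $[U]$. Since $[V_j]+[V'_j]=\sum_ia_{ij}[U_i]$, that coordinate of $[V_j]$ is at most $9$ times that of $[U]$ in absolute value. In a coordinate where $[U]$ vanishes, so do all the $[U_i]$, and $[T_0]=[\Lambda]+[U_0]$ has entry $1$. As $V_j$ is a summand of $T_0$, its entry is $0$ or $1$.
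\end{proof}

\subsection{Lattice points with a given presilting part}

Let $\Gamma_U$ be the set of $\bg\in\bZ^n$ for which the object $G$ of Theorem~\ref{theo::GLFS} satisfies $\add G=\add U$. These sets cover $\bZ^n$.

Let $\bg\in\Gamma_U$, and let $G\oplus H$ and $M$ be as in that theorem. Since $G$ is a direct summand of a complex $P^{\bg_-}\to P^{\bg_+}$, we have $|[U]|\le|\bg|$. By \eqref{eq::euler} and $M\cong\tau M$, the equalities $e(U,H)=e(H,U)=0$ say that $M\in\cW_U$. For the same reason,
\begin{equation}\label{eq::skew}
\langle\bg,N\rangle=\langle[H],N\rangle=\dim\Hom(M,N)-\dim\Hom(N,M)\qquad\text{for }N\in\cW_U.
\end{equation}
If $U$ is silting, then $\cW_U=0$, so $H=0$ and $\Gamma_U\subset\Omega$.

\begin{lemma}\label{lemm::line}
Suppose that $U$ is not silting, and put $w=[V]$. Then no two elements of $\Gamma_U$ differ by a positive integer multiple of $w$.
\end{lemma}
\begin{proof}
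Suppose that $\bg$ and $\bg'=\bg+mw$ lie in $\Gamma_U$, with $m\ge1$. Let $X$ and $X'$ be general objects of these classes, with associated modules $M,M'\in\cW_U$. By \eqref{eq::mutation}, the length of an object $N$ of $\cW_U$ is
\[
\ell(N)=\dim\Hom(V,N)=\langle w,N\rangle=e(V',N).
\]
Formula \eqref{eq::skew} gives $\langle\bg'-\bg,M'\rangle=\langle\bg'-\bg,M\rangle$. Hence $\ell(M)=\ell(M')$. This number is positive. Otherwise $\bg$ and $\bg'$, and thus $w$, would lie in the span of the $[U_i]$.

Put $w'=[V']$. By \eqref{eq::mutation}, the vector $u=w+w'$ is the class of an object of $\add U$. Since $U\oplus V'$ is presilting and $X$ is general, we have $e(w',\bg)=e(V',X)=\ell(M)$. Lemma~\ref{lemm::e}(2) then gives
\[
e(w',\bg'+mw')=e(w',\bg+mu)=e(w',\bg)=\ell(M).
\]
On the other hand, $e(V',X')=\ell(M')>0$, so there is a non-split triangle $X'\to Y\to V'\to\Sigma X'$, with $Y\in\cK$. In the exact sequence
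\[
\Hom(V',V')\to\Hom(V',\Sigma X')\to\Hom(V',\Sigma Y)\to0,
\]
the first map is non-zero. So $e(V',Y)<\ell(M')$. The object $Y\oplus(V')^{m-1}$ has class $\bg'+mw'$, whence $e(w',\bg'+mw')<\ell(M')=\ell(M)$. This is a contradiction.
\end{proof}

Let $D_U$ be the convex cone of all $\theta\in\bR^n$ such that $\langle\theta,-\rangle$ is non-negative on the quotients of $H^0U$ and non-positive on the submodules of $H^{-1}\nu U$. This is the closed interval neighbourhood of Asai and Iyama; see \cite{As22,As26} for its relation to the completions of $U$. By \eqref{eq::euler}, it contains $[X]$ whenever $e(X,U)=e(U,X)=0$. In particular, it contains $\Gamma_U$ and $C(T)$. Put
\[
\mu_U=\vol(D_U\cap\bB_1).
\]

\begin{lemma}\label{lemm::overlap}
Suppose that $\theta$ lies on no rational hyperplane. If $\theta\in D_U\cap D_{U'}$, then $U\oplus U'$ is presilting. Consequently, $\theta$ lies in $D_U$ for at most $2^n$ basic presilting objects $U$.
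\end{lemma}
\begin{proof}
The image $I$ of a map $H^0U\to H^{-1}\nu U'$ satisfies $\langle\theta,I\rangle=0$, so $I=0$. Hence $e(U',U)=0$, and symmetrically $e(U,U')=0$. The last assertion follows because a presilting object has at most $n$ non-isomorphic indecomposable summands.
\end{proof}

From now on, $c_1,c_2,\dots$ denote positive constants which depend only on $n$.

\begin{lemma}[Counting lattice points]\label{lemm::count}
Let $\rho\ge1$, and suppose that $U$ is not silting. Then $\Gamma_U\cap\bB_\rho$ is empty if $\|U\|>\rho$, and has at most $c_1\rho^{n-1}\|U\|\mu_U$ elements otherwise.
\end{lemma}
\begin{proof}
The first assertion follows from $|[U]|\le|\bg|$. Let $\|U\|\le\rho$. By Proposition~\ref{prop::nine}, we have $|w|\le b\|U\|$ with $b=n(n+9)$. Let $Q\subset C(T)$ be the half-open parallelepiped spanned by the $[U_i]$ and the $[V_j]$. It is a fundamental domain for $\bZ^n$. By Lemma~\ref{lemm::line}, the sets
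\[
\bg+mw+Q,\qquad\bg\in\Gamma_U\cap\bB_\rho,\quad m\in\bZ,\quad0\le m\le\rho/\|U\|,
\]
are pairwise disjoint. They have volume $1$ and lie in $D_U\cap\bB_{(2+2b)\rho}$. Therefore
\[
\#(\Gamma_U\cap\bB_\rho)\cdot\rho/\|U\|\le(2+2b)^n\rho^n\mu_U.\qedhere
\]
\end{proof}

\subsection{Proof of the volume estimate}

For $\rho\ge1$, define the following sums over all basic presilting objects:
\[
s(\rho)=\sum_{\|U\|\le\rho}\frac{\|U\|}{\rho}\,\mu_U,\qquad
F(\rho)=\sum_U\min\Bigl(1,\frac{\|U\|}{\rho}\Bigr)\mu_U.
\]
The function $F$ is non-increasing, and $F(1)\le2^n\vol\bB_1$ by Lemma~\ref{lemm::overlap}. The term $U=0$ shows that $s(\rho)\ge\rho^{-1}\vol\bB_1$.

By Lemma~\ref{lemm::count}, at most $c_1\rho^ns(\rho)$ lattice points of $\bB_\rho$ lie outside $\Omega$. Any other lattice point of $\bB_\rho$ has the form $\sum a_i[T_i]$, where $T$ is basic silting and the $a_i$ are positive integers. By sign-coherence, $\|T\|\le\rho$, and the box
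\[
\Bigl\{\sum_i b_i[T_i]\ \Bigm|\ a_i-1<b_i\le a_i\Bigr\}
\]
lies in $\Omega_\rho\cap\bB_\rho$. These boxes have volume $1$ and are pairwise disjoint. Since $\bB_\rho$ contains at least $\rho^n\vol\bB_1-c_2\rho^{n-1}$ lattice points, rescaling gives
\begin{equation}\label{eq::volume}
\vol(\bB_1\setminus\Omega_\rho)\le c_1s(\rho)+c_2/\rho\le c_3s(\rho).
\end{equation}

Now let $\theta\in\Omega_\rho$ lie on no rational hyperplane. Then $\theta\in D_T$ for some silting $T$ with $\|T\|\le\rho$. If also $\theta\in D_U$, then $U$ is a summand of $T$ by Lemma~\ref{lemm::overlap}, so $\|U\|\le\rho$. Using that lemma again, we get
\[
F(\rho)-s(\rho)=\sum_{\|U\|>\rho}\mu_U\le2^n\vol(\bB_1\setminus\Omega_\rho).
\]
By \eqref{eq::volume}, it follows that $F(\rho)\le c_4s(\rho)$, where $c_4=1+2^nc_3$. Doubling $\rho$ halves the terms of $F(\rho)$ with $\|U\|\le\rho$ and does not increase the others. Thus
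\[
F(2\rho)\le F(\rho)-\tfrac12s(\rho)\le\Bigl(1-\frac1{2c_4}\Bigr)F(\rho).
\]
Define $\varepsilon>0$ by $2^{-\varepsilon}=1-1/(2c_4)$. Then $s(\rho)\le F(\rho)\le c_5\rho^{-\varepsilon}$, and \eqref{eq::volume} gives the first assertion of Theorem~\ref{theo::measure}.

For the second, let $0<\delta<1$. A point within distance $\delta$ of $\bB_1\setminus\Omega$ lies in $\bB_2$. Either it is outside $\Omega_\rho$, or it is within distance $\delta$ of a facet of some $C(T)$ with $\|T\|\le\rho$. There are at most $c_6\rho^n$ such cones, since each has a lattice point of $\bB_\rho$ in its interior. So the $\delta$-neighbourhood of $\bB_1\setminus\Omega$ has volume at most $c_7(\rho^{-\varepsilon}+\delta\rho^n)$. For $\rho=\delta^{-1/(n+\varepsilon)}$, this equals $2c_7\delta^{\varepsilon/(n+\varepsilon)}$. Hence the upper box dimension of $\bB_1\setminus\Omega$ is at most $n-\varepsilon/(n+\varepsilon)$, and so is the Hausdorff dimension of the cone $\bR^n\setminus\Omega$. This completes the proof of Theorem~\ref{theo::measure}.\qed

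\section{Algebras with two simple modules}\label{sect::rankTwo}

When $n=2$, Proposition~\ref{prop::plane} applies to the whole space.

\begin{theorem}\label{theo::rankTwo}
Let $\Lambda$ be a finite-dimensional basic algebra with two simple modules.
\begin{enumerate}
\item The following are equivalent: $\Lambda$ is $E$-tame; every irrational ray lies in $\Omega$; $\Lambda$ is $\tau$-tilting tame; $\Lambda$ is $\bg$-tame.
\item If $\Lambda$ is $\tau$-tilting infinite, then some lattice point lies outside the fan. Moreover, for some $\theta\in\bZ^2$ there are infinitely many pairwise non-isomorphic $\theta$-stable bricks with the same dimension vector.
\end{enumerate}
\end{theorem}
\begin{proof}
In (1), the first condition implies the second by Proposition~\ref{prop::plane}. The second implies the third because there are only countably many rational rays, and the third clearly implies the fourth. The fourth implies the first by Corollary~\ref{coro::closure}.

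For (2), suppose that every lattice point lies in the fan. Then $\Lambda$ is $E$-tame, so by (1) the fan also contains every irrational ray. It is thus complete, and $\Lambda$ is $\tau$-tilting finite by Theorem~\ref{theo::Asai}. Finally, \cite[Theorem A]{MP} states that any algebra with a lattice point outside its fan has infinitely many bricks of one dimension vector which are stable for a common integral weight.
\end{proof}

\end{document}
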